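# Translation-invariant valuations on polytopes: an inversion formula and the continuous classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kusejko and Parapatits classified the simple translation-invariant valuations on polytopes. We strengthen their theorem by a universal inversion formula, and we describe the valuations in it that are continuous. They occur exactly in the positive degrees $n,n-1,n-2,n-3$, so the Klain–Schneider theorem fails on polytopes in precisely two degrees. We deduce this from a description of all continuous translation-invariant valuations on polytopes, simple or not.

## 1. Results

Let $\mathcal P^n\subset\mathcal K^n$ be the spaces of convex polytopes and convex bodies in $\mathbb R^n$, with the Hausdorff metric. Let $\mathbb S$ be the unit sphere. **All valuations below are real-valued and translation-invariant.** A valuation is *simple* if it vanishes on polytopes of dimension less than $n$.

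### What was known

For an orthonormal frame $U=(u_1,\dots,u_{n-k})$, let $P_U$ be the face of $P$ obtained by taking faces successively in the directions $u_1,u_2,\dots$. The frame is *$P$-tight* if $\dim P=n$ and each step lowers the dimension by one. A function of $U$ is *odd* if it is odd in each $u_i$. Kusejko and Parapatits [KP] proved that the simple valuations are exactly the sums
$$\phi=\sum_{k=1}^n\phi_k,\qquad \phi_k(P)=\sum_{P\text{-tight }(n-k)\text{-frames }U}\alpha_U\big(V_k(P_U)\big),\tag{1}$$
where each $\alpha_U:\mathbb R\to\mathbb R$ is additive and $U\mapsto\alpha_U$ is odd. When $\alpha_U(x)=c(U)x$, we write $\phi_k=\Psi_c$. The $\Psi_c$ go back to Hadwiger [Ha], and they are exactly the simple $k$-homogeneous valuations [KP]. For $k=1$, Knoerr [Kn] recently expressed $c$ through values of $\phi$ on simplices. He deduced Hadwiger's characterization of intrinsic volumes for measurable valuations on $\mathcal P^n$.

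On $\mathcal K^n$, Klain [Kl] and Schneider [S96] proved that the continuous simple valuations are $cV_n(K)+\int f\,dS_K$. Here $f$ is odd and continuous, and $S_K$ is the surface area measure. Alesker [A01] proved that all continuous valuations on $\mathcal K^n$ are limits of linear combinations of mixed volumes.

On $\mathcal P^n$, the paper [KP] asks whether the Klain–Schneider theorem holds, and it records the open problem of whether every continuous valuation extends to $\mathcal K^n$. Knoerr [Kn] raises the extension problem again. He also asks whether Alesker's finiteness theorem, for compact groups transitive on $\mathbb S$, holds on $\mathcal P^n$. Weakly continuous valuations without a continuous extension were found in [HHW, A14, Wa].

### What is new

Simplices may be degenerate. Regularity *on simplices* refers to the function $(x_0,\dots,x_n)\mapsto\phi(\operatorname{conv}\{x_0,\dots,x_n\})$.

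**Theorem 1.** For $1\le k\le n$ there are finitely many signs $s_i$ and simplices $T_i(U)$, whose vertices are bounded Borel functions of the $(n-k)$-frame $U$, such that every simple valuation $\phi$ satisfies (1) with
$$\alpha_U(x)=\sum_i s_i\,\phi_k\big(x^{1/k}T_i(U)\big)\qquad(x\ge0).\tag{2}$$
Moreover, $\phi$ is locally bounded, Borel, or continuous on simplices if and only if each $\phi_k$ equals $\Psi_c$ with $c$ bounded, Borel, or continuous, respectively.

Continuity on all of $\mathcal P^n$ is more restrictive. For $1\le k\le n-1$, let $\mathrm{Val}_k$ be the space of continuous $k$-homogeneous valuations on $\mathcal P^n$. Put
$$\mathbb F_k=\{(L,u): L\text{ a }k\text{-dimensional linear subspace},\ u\in\mathbb S\cap L^\perp\}.$$
For a face $F$ of $P$, let $L_F$ be its direction space, $N(F,P)$ its normal cone, and $n(F,P)=N(F,P)\cap\mathbb S$. As in [HHW], a function $f\in C(\mathbb F_k)$ defines a valuation
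$$\Phi_f(P)=\sum_{\dim F=k}V_k(F)\int_{n(F,P)}f(L_F,u)\,du .$$

Call a continuous function or valuation *finite* if its $SO(n)$-rotates span a finite-dimensional space. Polynomials in $u$ and the orthogonal projection $\pi_L$ are finite. Call $f$ *quadratic* if, for every $(k+1)$-dimensional subspace $H$ and every unit $u\perp H$, the function $v\mapsto f(H\cap v^\perp,u)$ on $\mathbb S\cap H$ is the restriction of a quadratic form.

**Theorem 2.** Let $1\le k\le n-1$.

(a) $\Phi_f\in\mathrm{Val}_k$ for every continuous $f$.

(b) The finite elements of $\mathrm{Val}_k$ are exactly the $\Phi_f$ with $f$ finite. The space $\mathrm{Val}_k$ consists exactly of their limits, uniformly on compact subsets of $\mathcal P^n$.

(c) For finite $f$, the valuation $\Phi_f$ extends continuously to $\mathcal K^n$ if and only if $f$ is quadratic.

(d) An even element of $\mathrm{Val}_k$ is determined by its values on polytopes of dimension at most $k+2$. An odd element is determined by its values on polytopes of dimension at most $k+3$.

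For $f$ independent of $u$, the extension problem was solved by Wannerer [Wa].

Define $\mathcal Hf(L,w)=\int_{\{u\in\mathbb S\cap L^\perp:\ \langle u,w\rangle>0\}}f(L,u)\,du$.

**Theorem 3.** Let $n\ge2$. The continuous simple valuations on $\mathcal P^n$ are exactly the functions
$$cV_n(P)+\int_{\mathbb S}f_1\,dS_P+\psi_{n-2}(P)+\psi_{n-3}(P).$$
Here $f_1$ is odd and continuous, and $\psi_k=0$ if $k\le0$. Otherwise $\psi_k$ is a limit, uniformly on compact sets, of valuations $\Phi_f$ with $f\in C(\mathbb F_k)$ satisfying the following condition.

- For $k=n-2$: $f$ is even in $u$, and $\int_{\mathbb S\cap L^\perp}f(L,u)\,du=0$ for all $L$.
- For $k=n-3$: $f$ is odd in $u$, and for each $(n-2)$-dimensional subspace $H$ the function $w\mapsto\mathcal Hf(H\cap w^\perp,w)$ is linear on $\mathbb S\cap H$.

The $\psi_{n-2}$ form an infinite-dimensional space for $n\ge3$, and so do the $\psi_{n-3}$ for $n\ge4$. No nonzero $\psi_k$ extends continuously to $\mathcal K^n$.

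**Corollary 4.** The three questions above have negative answers.

(a) On $\mathcal P^3$, take $c(u,v)=\langle u,e_1\rangle\langle v,e_1\rangle^3$. Then $\Psi_c$ is a nonzero continuous simple valuation of degree one, with no continuous extension to $\mathcal K^3$.

(b) For $d\ge2$, the continuous $U(d)$-invariant valuations on polytopes in $\mathbb C^d$ form an infinite-dimensional space.

## 2. Preliminaries

We use the following standard facts [S14, Chapter 6].

- A valuation on $\mathcal P^n$ extends linearly to the span of the indicator functions of polytopes.
- It is a sum of rationally homogeneous parts $\phi_0,\dots,\phi_n$, each a fixed linear combination of the maps $P\mapsto\phi(jP)$, $1\le j\le n+1$. The part $\phi_0$ is constant. If $\phi$ is continuous, then $\phi_n$ is a multiple of volume.
- (McMullen [Mc].) Every $\phi\in\mathrm{Val}_k$ has the form
$$\phi(P)=\sum_{\dim F=k}V_k(F)\,\theta(N(F,P)),\tag{3}$$
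where $\theta$ is a function on polyhedral cones of dimension at most $n-k$. It is additive under dissection of $(n-k)$-dimensional cones and vanishes on cones of lower dimension.

By triangulation and approximation, a continuous valuation is determined by its values on nondegenerate $n$-simplices. By homogeneity and continuity at $\{0\}$, an element of $\mathrm{Val}_k$ is bounded on the polytopes in any fixed ball.

Let $p_j$ be a polynomial approximate identity on $SO(n)$. For $\phi\in\mathrm{Val}_k$, the valuations $\int p_j(\rho)\phi(\rho P)\,d\rho$ are finite and converge to $\phi$ uniformly on compact sets. This averaging preserves parity, and it preserves vanishing on polytopes of dimension at most a given number. Conversely, such limits of continuous functions on the metric space $\mathcal P^n$ are continuous. So it suffices to prove the classification and vanishing statements for finite valuations.

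Let $W\subset\mathrm{Val}_k$ be a finite-dimensional invariant subspace. The group $SO(n)$ is transitive on $\mathbb F_k$. If $\psi\mapsto f^\psi$ is an equivariant linear map from $W$ to functions on $\mathbb F_k$, then $\rho\mapsto f^\psi(\rho z_0)=f^{\rho^{-1}\psi}(z_0)$ is a matrix coefficient of $W$. Hence the images of all such maps lie in one finite-dimensional space $C_W$ of finite functions.

We write $B(u,\varepsilon)$ for the open spherical cap with centre $u$ and radius $\varepsilon$.

## 3. Proof of Theorem 1

**Continuous coefficients.** We first show, by induction on $n-k$, that $\Psi_c$ is continuous on simplices if $c$ is continuous. This is clear for $k=n$, and it is clear at nondegenerate simplices.

Let nondegenerate simplices $T_j$ converge to a degenerate simplex $T$. Pass to a subsequence along which the facet normals converge to $u_0,\dots,u_n$, and let $F_i$ be the limits of the facets. On simplices in a fixed ball, $|\Psi_c|\le C\|c\|_\infty$. Together with the induction hypothesis, this gives
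$$\Psi_c(T_j)\to\sum_i\Psi_{c(u_i,\cdot)}(F_i).$$
Only the $(n-1)$-dimensional $F_i$ contribute. If there are any, then $T$ spans a hyperplane with normal $u$, and their $u_i$ equal $\pm u$. Those with $u_i=u$ tile $T$, and so do those with $u_i=-u$, as one sees by projecting the upper and lower boundaries of $T_j$. The sum is therefore zero by oddness.

**Homogeneous valuations.** We follow the induction of [Ha, KP], keeping track of regularity. The claim is that every simple $k$-homogeneous $\phi$ equals $\Psi_{c^\phi}$ for an odd function
$$c^\phi(U)=\sum_i a_i(U)\,\phi(T_i(U)).\tag{4}$$
Here the sum is finite, the $a_i$ and $T_i$ are bounded, Borel and independent of $\phi$, and $c^\phi$ is continuous whenever $\phi$ is continuous on simplices.

For $k=n$, the valuation is a multiple of volume. Let $k<n$, let $e=e_n$, and use induction on $n$.

In the representation of $\phi(Q+[0,he])$ with $Q\subset e^\perp$, the contributions of top and bottom faces cancel. Thus $\phi(Q+[0,he])=h\phi'(Q)$, where $\phi'$ is simple and $(k-1)$-homogeneous. If $k=1$, then $\phi'=0$ and we put $c_1=0$. Otherwise put
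$$c_1(U)=\max\Big(0,\,1-2\sum_i\langle u_i,e\rangle^2\Big)\,c^{\phi'}(r(U)),$$
where $r$ is projection to $e^\perp$ followed by Gram–Schmidt. The function $c_1$ is odd, and $\psi=\phi-\Psi_{c_1}$ vanishes on all prisms $Q+[0,he]$.

For $\langle u,e\rangle\ge0$ and a polytope $Q$ parallel to $u^\perp$, translate $Q$ above $e^\perp$ and set
$$\psi_u(Q)=\psi\big(\operatorname{conv}(Q\cup\pi_{e^\perp}Q)\big).$$
This is a well-defined simple $k$-homogeneous valuation on $u^\perp$, and it is zero if $u\perp e$. Identify $u^\perp$ with $e^\perp$ by the shortest rotation taking $u$ to $e$. Put $c_2(u,\cdot)=c^{\psi_u}$ and extend $c_2$ oddly in $u$. Comparing the regions below the upper and lower facets of a polytope gives $\psi=\Psi_{c_2}$. Set $c^\phi=c_1+c_2$.

A truncated prism over an $(n-1)$-simplex has a standard triangulation into $n$ simplices on the same vertices. Also, $\Psi_{c_1}(T)$ is a combination of boundedly many values of $c_1$, with Borel frames and locally bounded Borel weights. Hence $c^\phi$ has the form (4).

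Suppose $\phi$ is continuous on simplices. Then so is $\phi'$, so $c_1$ is continuous and $\psi$ is continuous on simplices. Thus $\psi_u$ depends continuously on $u$, uniformly on simplices in a ball. By (4) in dimension $n-1$, the function $c_2$ is continuous on $\{\langle u,e\rangle\ge0\}$. It vanishes for $u\perp e$, so it is continuous everywhere. This proves the claim.

The identity $a\phi(T)=\phi(a_+^{1/k}T)-\phi(a_-^{1/k}T)$ lets us replace the $a_i$ by constant signs $s_i$.

**General valuations.** Grouping sign changes of frames in (1) writes $\phi_k=\sum_\iota\beta_\iota\circ H_\iota$. The $\beta_\iota$ are additive, the $H_\iota$ are simple and $k$-homogeneous, and only finitely many $H_\iota$ are nonzero on any given polytope. The right side of (2) equals $\sum_\iota\beta_\iota(x\,c^{H_\iota}(U))$. This is additive in $x$, odd in $U$, and represents $\phi_k$.

If $\phi$ has one of the three regularity properties, so does $\phi_k$. The additive function (2) is then locally bounded or measurable, hence linear, and $c(U)=\alpha_U(1)$ has the required regularity. The converse was proved above for continuous $c$ and is immediate in the other two cases. ∎

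## 4. Proof of Theorem 2(a)

From now on $m=n-k$. Write $\Phi_f(P)=\int f\,d\mu_P$, where $\mu_P$ is a positive measure on $\mathbb F_k$. Its marginal on $\mathbb S$ is a constant multiple of the $k$th area measure, which depends weakly continuously on $P$.

Let $A\in GL(n)$ multiply $k$-volume in $L$ by $D_A(L)$. The map $u\mapsto A^{-T}u/|A^{-T}u|$ on $\mathbb S\cap L^\perp$ has Jacobian $D_A(L)|\det A|^{-1}|A^{-T}u|^{-m}$. Weak continuity of the area measure of $AP$ therefore shows that $\int\eta(u)D_A(L)^2\,d\mu_P$ is continuous in $P$ for every $\eta\in C(\mathbb S)$. If $A^TA=\mathrm{id}+w\otimes w$, then $D_A(L)^2=1+|\pi_Lw|^2$. So
$$P\mapsto\int\eta(u)\,|\pi_Lw|^2\,d\mu_P\tag{5}$$
is continuous. This fact is also contained in [HS].

The rest is an argument in the spirit of Reshetnyak's continuity theorem. Let $P_j\to P$, and let $\mu$ be a weak limit point of the bounded sequence $\mu_{P_j}$. Then $\mu$ and $\mu_P$ have the same marginal on $\mathbb S$. They also give the same integrals (5), for all bounded Borel $\eta$.

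The marginal is carried by the disjoint sets $\operatorname{relint}n(F,P)$ with $\dim F=k$. Take $\eta$ to be the indicator of one of these sets, and take $w\perp L_F$. The integral vanishes for $\mu_P$, hence for $\mu$. Thus $L=L_F$ holds $\mu$-almost everywhere over this set, and $\mu=\mu_P$. ∎

## 5. The kernel of a continuous valuation

Fix $\phi\in\mathrm{Val}_k$ and $\theta$ as in (3). On $\mathbb S^m$ define
$$g(\xi_1,\dots,\xi_m)=|\xi_1\wedge\dots\wedge\xi_m|\;\theta(\operatorname{pos}\{\xi_1,\dots,\xi_m\}).$$
For finitely supported signed measures $\lambda_i$ on $\mathbb S$, write $g(\lambda_1,\dots,\lambda_m)$ for the integral of $g$ against their product. Let $\mathcal N$ be the space of such measures with $\int\xi\,d\lambda(\xi)=0$.

Call a function of $(\xi_1,\dots,\xi_m)$ *trivial* if it is a sum of functions, each linear in one of the variables. Trivial functions vanish on $\mathcal N^m$. Given linearly independent $o_j\in\mathbb S$ and a unit vector $\xi=\sum a_jo_j$, put $\lambda_\xi=\delta_\xi-\sum a_j\delta_{o_j}\in\mathcal N$. For any function $h$, expanding the product shows that
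$$h(\xi_1,\dots,\xi_m)-h(\lambda_{\xi_1},\dots,\lambda_{\xi_m})\quad\text{is trivial.}\tag{6}$$
The summands are continuous if $h$ is.

The next lemma is a case of the translative integral formula; compare [We].

**Lemma 5.** For polytopes $P_i$ and $r_i>0$, the integral
$$\int\phi\big(r_1P_1\cap(r_2P_2+x_2)\cap\dots\cap(r_mP_m+x_m)\big)\,dx_2\cdots dx_m\tag{7}$$
is a polynomial of degree at most $n$ in each $r_i$. The coefficient of $(r_1\cdots r_m)^{n-1}$ is $g(S_{P_1},\dots,S_{P_m})$.

*Proof.* For almost all translations, the $k$-faces of the intersection are the nonempty transversal intersections of faces $F_i$ whose codimensions sum to $m$. The normal cone of such a face is $\sum N(F_i,P_i)$. By Fubini's theorem, the integral of its $k$-volume is $\prod r_i^{\dim F_i}V_{\dim F_i}(F_i)$ times a factor depending only on the $L_{F_i}$. For $(n-1)$-faces with unit normals $\xi_i$, this factor is $|\xi_1\wedge\dots\wedge\xi_m|$. Now use (3). ∎

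In particular, this coefficient is a fixed linear combination of the values of (7) at $r_i\in\{1,\dots,n+1\}$.

**Lemma 6.** There is a continuous symmetric function $G$ on $\mathbb S^m$, depending linearly and equivariantly on $\phi$, such that $G-g$ is trivial.

*Proof.* Take $o_j=e_j$, and put $\sigma=2\sum_j(\delta_{e_j}+\delta_{-e_j})$. By Minkowski's existence, uniqueness and stability theorems [S14, Chapter 8], $\sigma+\lambda_\xi$ is the surface area measure of an $n$-polytope depending continuously on $\xi$. The measure $\sigma$ is that of a cube.

For $n$-polytopes and almost all translations, the intersection in (7) is empty or has interior points. So (7) is continuous in these polytopes, by dominated convergence. By Lemma 5 and multilinearity, $G_0(\xi_1,\dots,\xi_m)=g(\lambda_{\xi_1},\dots,\lambda_{\xi_m})$ is continuous.

Obtain $G$ from $G_0$ by removing, in each variable, the $L^2$-projection onto linear functions. By (6), $G-g$ is trivial. Again by (6), $G$ is the only continuous function that agrees with $g$ on $\mathcal N^m$ and is orthogonal to linear functions in each variable. Surface area measures of polytopes span $\mathcal N$, so Lemma 5 gives linearity and equivariance. ∎

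If $m=1$, this gives $\phi(P)=\int G\,dS_P$, which proves Theorem 2(b,c) in that case. Until the end of Section 7, assume $m\ge2$.

**Lemma 7.** Let $E$ be an $m$-dimensional subspace, and let $\Omega$ be an open cap in a hemisphere of $\mathbb S\cap E$. Then $G$ is trivial on $\Omega^m$, with continuous summands.

*Proof.* By (6), it suffices to show that $g(\lambda_1,\dots,\lambda_m)=0$ for $\lambda_i\in\mathcal N$ supported in $\Omega$. By additivity of $\theta$, this holds if the function
$$\sum_{\xi_1,\dots,\xi_m}\Big(\prod_i\lambda_i(\{\xi_i\})\Big)\,|\xi_1\wedge\dots\wedge\xi_m|\;\mathbf 1_{\operatorname{pos}\{\xi_1,\dots,\xi_m\}}$$
vanishes almost everywhere on $E$.

Cross a hyperplane $E\cap v^\perp$ at a generic point, in the direction of the unit vector $v\in E$. A term jumps only if the point lies in one of the facets of its cone, say the one omitting $\xi_i$. Apart from the weights, the jump is $|\bigwedge_{j\ne i}\xi_j|\,\langle\xi_i,v\rangle$. Its sum against $\lambda_i$ is zero. So the function is almost everywhere constant. It vanishes on a half-space, so the constant is zero. ∎

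Let $\varepsilon^{2m-2}\omega(\varepsilon)$ be the supremum of $|g(\lambda_1,\dots,\lambda_m)|$ over all $\lambda_i\in\mathcal N$ of total variation at most one that are supported in a common cap of radius $\varepsilon$. The next lemma is the central estimate.

**Lemma 8.** If $\phi$ is finite, then $\omega(\varepsilon)$ is bounded as $\varepsilon\to0$. If $\phi$ also extends continuously to $\mathcal K^n$, then $\omega(\varepsilon)\to0$.

*Proof.* Constants depend only on $n$ and $\phi$. Fix $u\in\mathbb S$. Let $b_1,\dots,b_n\in u^\perp$ be the vertices of a centred regular simplex of inradius $4$, and let $o_j$ be the normalization of $u+\varepsilon b_j$. For small $\varepsilon$, every $\xi\in B(u,\varepsilon)$ equals $\sum a_jo_j$ with $C^{-1}\le a_j\le C$. Every $\lambda\in\mathcal N$ supported in this cap equals $\sum\lambda(\{\xi\})\lambda_\xi$. So it suffices to estimate $g(\lambda_{\xi_1},\dots,\lambda_{\xi_m})$.

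Consider the half-open simplex
$$T_\xi=\{x:\ \langle x,o_j\rangle\le\varepsilon^2\text{ for all }j,\ \ \langle x,\xi\rangle>0\}.$$
On it, $|\langle x,o_j\rangle|\le C\varepsilon^2$ for all $j$, and therefore
$$|x|\le C\varepsilon,\qquad|\langle x,u\rangle|\le C\varepsilon^2.\tag{8}$$
Its missing facet $F_\xi$ contains a ball of radius $\varepsilon/C$ in $\xi^\perp$. Since surface area measures lie in $\mathcal N$,
$$S_{\overline{T_\xi}}-S_{F_\xi}=-V_{n-1}(F_\xi)\,\lambda_\xi.\tag{9}$$

Let $\Lambda=r_1T_{\xi_1}\cap\bigcap_{i\ge2}(r_iT_{\xi_i}+x_i)$ be nonempty, where $1\le r_i\le n+1$. Then each $x_i$ satisfies (8), with a larger $C$. Hence
$$u+\Lambda=\bigcap_iD_i\setminus\bigcup_{j=1}^mD_j',$$
where the $D_i$ and $D'_j$ are half-spaces $\{\langle x,v\rangle\le t\}$ with $v\in B(u,C\varepsilon)$ and $|t-1|\le C\varepsilon^2$. Also $u+\Lambda\subset(1+C_1\varepsilon^2)B^n$, where $B^n$ is the unit ball.

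Choose a polytope $K$ between $(1+C_1\varepsilon^2)B^n$ and $(1+2C_1\varepsilon^2)B^n$. For $\Gamma\subset\{1,\dots,m\}$, put $Q_\Gamma=\bigcap_iD_i\cap\bigcap_{j\in\Gamma}D'_j$. For every rotation $\rho$, inclusion–exclusion and $\sum_\Gamma(-1)^{|\Gamma|}=0$ give
$$\phi(\rho\Lambda)=\sum_\Gamma(-1)^{|\Gamma|}\big[\phi(K\cap\rho Q_\Gamma)-\phi(K)\big].$$

The set $K\setminus\rho Q_\Gamma$ lies within distance $C_2\varepsilon$ of $\rho u$. Choose at least $\varepsilon^{1-n}/C$ rotations $\rho_a$ such that the points $\rho_au$ are more than $2C_2\varepsilon$ apart. For fixed $\rho$ and $\Gamma$, the sets $K\setminus\rho\rho_aQ_\Gamma$ are disjoint. So for every set $\mathcal A$ of indices,
$$\sum_{a\in\mathcal A}\big[\phi(K\cap\rho\rho_aQ_\Gamma)-\phi(K)\big]=\phi\Big(K\cap\bigcap_{a\in\mathcal A}\rho\rho_aQ_\Gamma\Big)-\phi(K).$$
Both polytopes on the right lie between the balls $(1\pm C\varepsilon^2)B^n$. Let $\gamma(\varepsilon)$ be the oscillation of $\phi$ on all such polytopes. It is bounded, and it tends to zero if $\phi$ extends continuously.

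Treating positive and negative terms separately gives $\sum_a|\phi(\rho\rho_a\Lambda)|\le2^{m+1}\gamma(\varepsilon)$. Integrating over $\rho$, we get
$$\int_{SO(n)}|\phi(\rho\Lambda)|\,d\rho\le C\gamma(\varepsilon)\varepsilon^{n-1}.$$
Since $\phi$ is finite, the functions $\rho\mapsto\phi(\rho\Lambda)$ lie in a fixed finite-dimensional space of matrix coefficients. Equivalence of norms gives $|\phi(\Lambda)|\le C\gamma(\varepsilon)\varepsilon^{n-1}$.

By (8), the translations with $\Lambda\neq\emptyset$ have measure at most $C\varepsilon^{(n+1)(m-1)}$. Apply Lemma 5 multilinearly to $\mathbf 1_{T_\xi}=\mathbf 1_{\overline{T_\xi}}-\mathbf 1_{F_\xi}$ and use (9):
$$\varepsilon^{(n-1)m}\,|g(\lambda_{\xi_1},\dots,\lambda_{\xi_m})|\le C\gamma(\varepsilon)\,\varepsilon^{n-1+(n+1)(m-1)}.$$
Thus $\omega(\varepsilon)\le C\gamma(\varepsilon)$. ∎

Applying (6) with these $o_j$, we obtain on every $B(u,\varepsilon)^m$
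$$G=(\text{trivial, with continuous summands})+O\big(\omega(C\varepsilon)\,\varepsilon^{2m-2}\big).\tag{10}$$

## 6. Proof of Theorem 2(b)

We express $\phi$ exactly through mixed volumes of piecewise linear interpolants. We then replace interpolation by smoothing and control the difference by (10).

**Proposition 9.** Let $\phi\in\mathrm{Val}_k$ be finite, and let $W$ be the span of its rotates. There are $f_\varepsilon,f^0_\varepsilon\in C_W$, for $1/\varepsilon$ a large integer, such that $\Phi_{f^0_\varepsilon}$ extends continuously to $\mathcal K^n$ and, for every nondegenerate $n$-simplex $\Delta$ and all sufficiently small $\varepsilon$,
$$|\phi(\Delta)-\Phi_{f_\varepsilon}(\Delta)|\le C\varepsilon,\qquad|\phi(\Delta)-\Phi_{f^0_\varepsilon}(\Delta)|\le C\omega(C\varepsilon).$$
Here and in the proof, $C$ may depend on $\phi$ and $\Delta$, but not on $\varepsilon$.

A finite-dimensional space of functions is closed under pointwise limits. So the first estimate gives $f\in C_W$ with $\phi=\Phi_f$ on nondegenerate simplices. By Theorem 2(a), equality holds on $\mathcal P^n$. **This proves Theorem 2(b).** In the same way, the second estimate and Lemma 8 give, for finite $\phi$,
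$$\phi\text{ extends continuously to }\mathcal K^n\iff\omega(\varepsilon)\to0.\tag{11}$$

*Proof of Proposition 9.*

**Step 1: mixed area measures.** Let $X$ be the union of the spherical simplices $n(F,\Delta)$ with $\dim F=k$. Let $Z$ be the union of their relative boundaries. Then $\dim X=m-1$ and $\dim Z=m-2$.

For a difference $y$ of support functions, let $\|y\|$ be the infimum of $\|h_K\|_\infty+\|h_{K'}\|_\infty$ over all representations $y=h_K-h_{K'}$. Extend mixed volumes and mixed area measures multilinearly to such functions, and put
$$M(y_2,\dots,y_m)=\tfrac1n\tbinom nk\,S(\Delta[k],y_2,\dots,y_m;\cdot),$$
$$\mathcal V(y_1,\dots,y_m)=\tbinom nk\,V(\Delta[k],y_1,\dots,y_m)=\int y_1\,dM(y_2,\dots,y_m).$$
We use these standard properties [S14, Chapter 5].

- $\mathcal V$ is symmetric, and both $\mathcal V$ and $M$ vanish if an argument is linear.
- The total variation of $M$ is at most $C\prod\|y_i\|$.
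- On an open set, $M$ depends only on the restrictions of $h_\Delta$ and the $y_i$ to that set.

Near any $u$, the function $h_\Delta$ is the support function of the face of $\Delta$ in direction $u$. The projection formula for mixed volumes [S14, Theorem 5.3.1] therefore shows that $M$ is carried by $X$, and that
$$M(y_2,\dots,y_m)=\tfrac1mV_k(F)\,S^{L_F^\perp}\big(y_2|_{L_F^\perp},\dots,y_m|_{L_F^\perp};\cdot\big)\quad\text{on }\operatorname{relint}n(F,\Delta).\tag{12}$$
The right side uses the mixed area measure in $L_F^\perp$. For smooth arguments, its density is the mixed discriminant of the matrices $\nabla^2y_i+y_i\,\mathrm{id}$ on $\mathbb S\cap L_F^\perp$.

Call $y$ *negligible* if it vanishes on $X$ and near $Z$. By locality and (12), $M$ vanishes if an argument is negligible.

Call $y$ *tame* if $|y|\le C$ and, on each cap of radius $\varepsilon$, it agrees with a function of norm at most $C/\varepsilon$. For tame arguments,
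$$|M|(B(u,\varepsilon))\le C\varepsilon^{1-m}.\tag{13}$$
A smooth $y$ with $|\nabla^jy|\le C\varepsilon^{-j}$ for $j\le2$ is tame. Indeed, restrict its $1$-homogeneous extension to the chart $u+x$, with $x\perp u$ and $|x|\le2\varepsilon$. Adding and subtracting $C\varepsilon^{-2}|x|^2$ writes it as a difference of bounded convex functions with Lipschitz constant $C/\varepsilon$. Each is the supremum of its affine tangents, hence the restriction of a support function of norm at most $C/\varepsilon$.

Maxima and minima of boundedly many tame functions are tame, because $\max(a-b,c-d)=\max(a+d,b+c)-(b+d)$.

**Step 2: three operators.** Let $v_0,\dots,v_n$ be the outer facet normals of $\Delta$. Every vector is uniquely $\sum t_iv_i$ with $\min t_i=0$. Subdivide the normal fan of $\Delta$ by the zero sets of
$$\ell_{abj}=t_a+\dots+t_b-j\varepsilon\sum_it_i\qquad(a\le b,\ \ 0\le j\le1/\varepsilon).$$
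The resulting simplicial fan $\Sigma$ is the cone over Freudenthal's subdivision of the simplices $\sum t_i=1$. These are cut into translates of finitely many fixed shapes, scaled by $\varepsilon$. For large $R$, the function $Rh_\Delta+\sum|\ell_{abj}|$ is the support function of a polytope $Q_0$ with normal fan $\Sigma$.

Let $\xi_i$ be the unit generators of the rays of $\Sigma$. Let $\chi_i$ be linear on each cone, with $\chi_i(\xi_j)=\delta_{ij}$. Define
$$Iy=\sum_iy(\xi_i)\chi_i,\qquad Jy(u)=c_\varepsilon\int_{\mathbb S}\kappa\big(|u-\xi|^2/\varepsilon^2\big)\,y(\xi)\,d\xi.$$
Here $\kappa\ge0$ is a fixed smooth bump function with $\kappa(0)>0$, and $c_\varepsilon$ is chosen so that $J$ fixes linear functions. Let $J_L$ be the same smoothing operator on $\mathbb S\cap L^\perp$. Extend its output to nearby points by $1$-homogeneity and composition with $\pi_{L^\perp}$.

For each $k$-face $F$, choose a smooth $\eta_F:\mathbb S\to[0,1]$ with $|\nabla^j\eta_F|\le C\varepsilon^{-j}$ for $j\le2$. We require that it equal $1$ on the points of $n(F,\Delta)$ at distance at least $C_0\varepsilon$ from $Z$, and that it be supported within distance $\varepsilon$ of these points. For a large fixed $C_0$, its support avoids $Z$ and all other $n(F',\Delta)$. Put
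$$A=I+\sum_F\eta_F\,(J_{L_F}-I).$$

Each of $I,J,A$ fixes linear functions up to negligible functions. Each is a sum of boundedly many operators
$$y\mapsto\int y(\xi)\,a_\xi\,d\tau(\xi),\tag{14}$$
where $\tau$ gives mass at most $C$ to each $\varepsilon$-cap, and $a_\xi$ is tame and supported in $B(\xi,C\varepsilon)$. In each case, either $\tau$ has finite support or $a_\xi(u)$ is smooth in $(\xi,u)$.

To check that $\chi_i$ and $\eta_F\chi_i$ are tame, recall that a continuous piecewise linear function is a maximum of minima of its linear pieces. The function $\chi_i$ has boundedly many pieces, each of size $O(1)$ and slope $O(1/\varepsilon)$ on $B(\xi_i,C\varepsilon)$. Multiplication by $\eta_F\ge0$ commutes with maxima and minima, so Step 1 applies.

**Step 3: comparing operators.** For operators $A_1,\dots,A_m$ of the form (14), define a signed measure on $X$ by
$$[A_1,\dots,A_m]=\int G(\xi_1,\dots,\xi_m)\;a^1_{\xi_1}\,M(a^2_{\xi_2},\dots,a^m_{\xi_m})\;d\tau_1\cdots d\tau_m,$$
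and extend this multilinearly. Put $\mathcal E(A_1)=[A_1,\dots,A_1](\mathbb S)$. For $A_1,A_2\in\{I,J,A\}$, put
$$\nu(A_1,A_2)=\sum_{i=0}^{m-1}[A_1-A_2,\underbrace{A_1,\dots,A_1}_{i},A_2,\dots,A_2].$$
Since $G$ and $\mathcal V$ are symmetric, telescoping gives
$$\mathcal E(A_1)-\mathcal E(A_2)=\nu(A_1,A_2)(\mathbb S).$$

On $B(u,\varepsilon)$, the measure $\nu(A_1,A_2)$ involves only the values of $G$ on $B(u,C\varepsilon)^m$. Trivial summands of $G$ contribute nothing. In the first variable this is because $A_1-A_2$ sends linear functions to negligible ones. In the other variables it is because $M$ annihilates linear and negligible functions. By (10) and (13),
$$|\nu(A_1,A_2)|\big(B(u,\varepsilon)\big)\le C\,\omega(C\varepsilon)\,\varepsilon^{m-1}.\tag{15}$$

**Step 4: $\mathcal E(I)=\phi(\Delta)$.** Since $I$ fixes linear functions, we may replace $G$ by $g$:
$$\mathcal E(I)=\sum g(\xi_{i_1},\dots,\xi_{i_m})\,\mathcal V(\chi_{i_1},\dots,\chi_{i_m}).$$
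Terms with repeated indices vanish.

For a simple polytope with normal fan $\Sigma$, differentiate the volume with respect to $m$ distinct support numbers. The result is $V_k(F_{i_1}\cap\dots\cap F_{i_m})/|\xi_{i_1}\wedge\dots\wedge\xi_{i_m}|$ if the corresponding facets $F_{i_j}$ meet, and zero otherwise. Apply this to $\Delta+sQ_0$ and let $s\to0$. For distinct indices we obtain
$$\mathcal V(\chi_{i_1},\dots,\chi_{i_m})=\frac{V_k(F)}{m!\,|\xi_{i_1}\wedge\dots\wedge\xi_{i_m}|}$$
if the $\xi_{i_j}$ span a cone of $\Sigma$ contained in $N(F,\Delta)$ for a $k$-face $F$, and zero otherwise. Additivity of $\theta$ and (3) give $\mathcal E(I)=\phi(\Delta)$.

**Step 5: $\mathcal E(A)=\mathcal E(I)$.** The measure $\nu(A,I)$ vanishes near $Z$. Near $u\in\operatorname{relint}n(F,\Delta)$, the restrictions of $Ay$ and $Iy$ to $L_F^\perp$ involve only the values of $y$ on $\Omega=B(u,C\varepsilon)\cap L_F^\perp$. By (12), $\nu(A,I)$ there involves only $G|_{\Omega^m}$, which is trivial by Lemma 7. Hence $\nu(A,I)=0$.

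**Step 6: the densities.** For fixed smooth arguments, $M$ gives a cap of radius $r$ total variation $O(r^{m-1})$. To see this, subtract linear Taylor parts and argue as for (13). So $M$ has no mass on $Z$, and (12) gives
$$\mathcal E(J)=\Phi_{f^0_\varepsilon}(\Delta)$$
for a continuous $f^0_\varepsilon$ built only from $G$ and $J$. As a function of $\Delta$, the quantity $\mathcal E(J)$ is an integral of mixed volumes with smooth functions. It therefore extends to a continuous valuation on $\mathcal K^n$, which extends $\Phi_{f^0_\varepsilon}$.

On $n(F,\Delta)$, at distance more than $C_0\varepsilon$ from $Z$, we have $Ay=J_{L_F}y$. There (12) gives
$$d\nu(A,J)=V_k(F)\,f^1_\varepsilon(L_F,u)\,du,$$
where $f^1_\varepsilon(L,u)$ is defined on all of $\mathbb F_k$ using only $G$, $J$ and $J_L$. The argument for (15), with second derivatives of size $O(\varepsilon^{-2})$ in the mixed discriminant, gives $|f^1_\varepsilon|\le C$.

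Both $f^0_\varepsilon$ and $f^1_\varepsilon$ are independent of $\Delta$. They depend linearly and equivariantly on $\phi$, so they belong to $C_W$. Put $f_\varepsilon=f^0_\varepsilon+f^1_\varepsilon$. By Steps 3–5,
$$\phi(\Delta)=\Phi_{f^0_\varepsilon}(\Delta)+\nu(A,J)(X).$$
The set $X$ is covered by $C\varepsilon^{1-m}$ caps of radius $\varepsilon$, so (15) gives the second estimate. The $C_0\varepsilon$-neighbourhood of $Z$ is covered by $C\varepsilon^{2-m}$ such caps. By (15) and Lemma 8, it contributes $O(\varepsilon)$ to $\nu(A,J)(X)$. It also contributes $O(\varepsilon)$ to $\Phi_{f^1_\varepsilon}(\Delta)$. This gives the first estimate. ∎

## 7. Proof of Theorem 2(c)

For $u\in\mathbb S$ and $v_2,\dots,v_m\in u^\perp$, put
$$q_u(v_2,\dots,v_m)=|v_2\wedge\dots\wedge v_m|^2\,f(\{u,v_2,\dots,v_m\}^\perp,u),$$
with value zero on dependent vectors. This function is continuous, symmetric and $2$-homogeneous in each variable. Taking $H=\{u,v_3,\dots,v_m\}^\perp$ shows that $f$ is quadratic exactly when every $q_u$ is a quadratic form in each variable separately.

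For $\Phi_f$, take $\theta(N)=\int_{N\cap\mathbb S}f(N^\perp,u)\,du$, and extend $g$ $1$-homogeneously in each variable. Uniform continuity of $f$ gives
$$g(u+\varepsilon x_1,\dots,u+\varepsilon x_m)=\frac{\varepsilon^{2m-2}}{(m-1)!}\Big(q_u(x_2-x_1,\dots,x_m-x_1)+o(1)\Big),\tag{16}$$
uniformly in $u$ and in bounded $x_i\in u^\perp$.

Suppose $f$ is quadratic. The leading term in (16) is then a polynomial of degree $2m-2<2m$. Each of its monomials is affine in some $x_i$, and so is trivial. Thus $\omega(\varepsilon)\to0$, and $\Phi_f$ extends by (11).

Conversely, suppose $\Phi_f$ extends, so that $\omega(\varepsilon)\to0$. Second differences in the chart $u+u^\perp$ correspond to elements of $\mathcal N$. So the leading term in (16) is annihilated by taking a second difference in every $x_i$. In the sense of distributions,
$$\Big(\sum_{i=2}^m\partial^{(i)}_a\Big)^2\prod_{i=2}^m\big(\partial^{(i)}_{b_i}\big)^2q_u=0\qquad(a,b_i\in u^\perp),$$
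where $\partial^{(i)}$ differentiates in $v_i$.

The terms of the expanded square have different multidegrees of homogeneity, so they vanish separately. Take the term $(\partial_a^{(2)})^2$, polarize in the $b_i$, and use Euler's identity to remove the derivatives in $v_3,\dots,v_m$. We find that all fourth derivatives of $q_u$ in $v_2$ vanish. Hence $q_u$ is a polynomial in $v_2$, and by homogeneity it is a quadratic form. ∎

## 8. Restrictions and simple valuations

### Proof of Theorem 2(d)

Let $j=2$ in the even case and $j=3$ in the odd case. Suppose $\phi$ vanishes on polytopes of dimension at most $k+j$. We may assume that $k+j<n$, and that $\phi=\Phi_f$ with $f$ finite. We may also assume that $f$ has the same parity in $u$ as $\phi$.

Let $E$ be a subspace of dimension $k+j$. Polar coordinates show that the restriction of $\phi$ to polytopes in $E$ is $\Phi_{f_E}$, where
$$f_E(L,w)=\int_{\mathbb S\cap(\mathbb Rw+E^\perp)}f(L,u)\,\langle u,w\rangle_+^{\,j-1}\,du.$$
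The function $f_E$ is $SO(E)$-finite and $\Phi_{f_E}=0$. By Theorem 2(c), $f_E$ is quadratic.

Fix $H$ of dimension $k+1$ and a unit vector $u_0\perp H$. Choose $H'$ of dimension $k+j-1$ with $H\subset H'\subset u_0^\perp$. Let $\sigma$ be a signed measure on $\mathbb S\cap H$ that annihilates quadratic forms, and put
$$p(u)=\int f(H\cap v^\perp,u)\,d\sigma(v).$$
Taking $E=H'+\mathbb Rw$ gives
$$\int_{\mathbb S\cap H'^\perp}p(u)\,\langle u,w\rangle_+^{\,j-1}\,du=0\qquad\text{for all }w\in H'^\perp.$$

If $j=2$, the cosine transform of the even function $p$ vanishes. If $j=3$, applying the Laplacian in $w$ shows that the hemispherical transform of the odd function $p$ vanishes. These transforms are injective on even and odd functions, respectively [Gr, §3.4]. Hence $p(u_0)=0$, and $f$ is quadratic.

So $\phi$ extends continuously to $\mathcal K^n$. The extension is additive under hyperplane cuts, hence is a valuation [S14, §6.2], and it vanishes in dimensions at most $k+j$. Applying the Klain–Schneider theorem successively in subspaces of increasing dimension gives $\phi=0$. ∎

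### Proof of Theorem 3

The homogeneous parts of a continuous simple valuation are continuous and simple. Degrees $0$ and $n$ are covered by Section 2. Let $\phi\in\mathrm{Val}_k$ be simple. By (1),
$$\phi(-P)=(-1)^m\phi(P).\tag{17}$$

**The cases $m=1$ and $m\ge4$.** For $m=1$, Lemma 6 gives $\phi=\int G\,dS_P$, and this is simple exactly when $G$ is odd. For $m\ge4$, we have $k+3\le n-1$, so $\phi=0$ by Theorem 2(d).

In the remaining cases it suffices, by Section 2, Theorem 2(b) and (17), to decide when $\Phi_f$ is simple for $f$ of parity $(-1)^m$.

**The case $m=2$.** Vanishing on $k$-dimensional polytopes is exactly the stated integral condition. Conversely, if $\dim P<n$, each $n(F,P)$ with $\dim F=k$ is a half-circle or a full circle. So the condition and evenness imply simplicity.

To construct examples, let $c$ be an odd $C^1$ function on $2$-frames, and put
$$f(\{u,v\}^\perp,u)=-\frac d{dt}\Big|_{t=0}c(u\cos t+v\sin t,\,-u\sin t+v\cos t).$$
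By oddness, the right side is unchanged when $v$ is replaced by $-v$, so $f$ is well defined. Along each circle, $f$ is the derivative of a $\pi$-periodic function. It is therefore even with mean zero.

Parametrize the normal arc of an $(n-2)$-face of an $n$-polytope at unit speed by $u(t)$, $a\le t\le b$. The two tight frames of this face are $(u(a),u'(a))$ and $(u(b),-u'(b))$. The fundamental theorem of calculus gives $\Psi_c=\Phi_f$. **Thus every odd $C^1$ coefficient in degree $n-2$ defines a continuous valuation on $\mathcal P^n$.**

Take any finite family of nondegenerate simplices, no two of which have parallel facets. Choose $c$ supported near the sign changes of one tight frame of one simplex. Then $\Psi_c$ can be made nonzero on that simplex and zero on the others. So the space is infinite-dimensional.

**The case $m=3$.** For a polytope $Q$ in a subspace $H$ of dimension $k+1=n-2$,
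$$\Phi_f(Q)=\int_{\mathbb S\cap H}\mathcal Hf(H\cap w^\perp,w)\,dS^H_Q(w).$$
By Minkowski's theorem, this vanishes for all $Q$ exactly when the integrand is linear. So the stated condition is necessary.

If the condition holds, the restriction of $\Phi_f$ to any hyperplane is a simple valuation of degree $k$ in dimension $k+2$. It is even by (17). It is also odd, so it vanishes. Hence $\Phi_f$ is simple.

To construct examples, note that $\mathcal H$ is equivariant and injective on odd functions. Isotypic components of $C(\mathbb F_k)$ are finite-dimensional, so $\mathcal H$ is bijective on odd finite functions. For a finite section $H\mapsto a(H)\in H$ of the tautological bundle over the Grassmannian of $(n-2)$-planes, define the odd finite function $f_a$ by
$$\mathcal Hf_a(L,w)=\langle a(L+\mathbb Rw),w\rangle.$$
The map $a\mapsto f_a$ is injective and equivariant, and every $\Phi_{f_a}$ is simple.

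Suppose these valuations spanned a finite-dimensional space. Then the invariant subspace $\{a:\Phi_{f_a}=0\}$ would have finite codimension. On this subspace $f_a$ is quadratic, by Theorem 2(c). So $a\mapsto(q_u)_{u\in\mathbb S}$ would embed it equivariantly into the sections of a finite-rank homogeneous bundle over $\mathbb S$, whose fibre is the space of quartic forms on $(u^\perp)^2$.

By Weyl's law, for a nonzero homogeneous vector bundle over a $d$-dimensional homogeneous space of $SO(n)$, the sum of the Casimir eigenspaces with eigenvalue at most $R^2$ has dimension comparable to $R^d$. An equivariant embedding preserves Casimir eigenvalues. It would therefore force $2(n-2)\le n-1$, which is false for $n\ge4$. So the space is infinite-dimensional.

Finally, a continuous extension of $\psi_{n-2}$ or $\psi_{n-3}$ to $\mathcal K^n$ would be a simple valuation of degree less than $n-1$. It would vanish by the Klain–Schneider theorem. ∎

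### Proof of Corollary 4

(a) Continuity was proved in the case $m=2$ above. On $\operatorname{conv}\{0,e_1,e_2,e_3\}$, only the slanted facet contributes, and the value is
$$\sqrt2\cdot\frac1{\sqrt3}\cdot\frac{-8+1+1}{6^{3/2}}=-\frac13.$$
By Theorem 3, there is no continuous extension.

(b) Take $k=1$ and $f_j(\mathbb Rv,u)=\langle v,iu\rangle^{2j}$ for unit $v\perp u$ and $j\ge2$. These functions are finite and $U(d)$-invariant. On a real $2$-plane $H\perp u$ containing $iu$, they become $\sin^{2j}t$. So no nontrivial linear combination of them is quadratic. By Theorem 2(a,c), the $\Phi_{f_j}$ are continuous and linearly independent. ∎
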